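\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\R}{\mathbb R}
\newcommand{\Sd}{\mathbb S^d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Bounds for all eigenvalues of Riesz potentials]
{Isoperimetric bounds for all eigenvalues of Riesz potentials and the sharp relativistic Cwikel--Lieb--Rozenblum inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the supremum of every eigenvalue of the weighted Riesz potential of order $\alpha$ in $\R^d$, over weights with a given $L^{d/\alpha}$ norm, when $d\le3$ and $d/3\le\alpha\le d/2$. This gives the optimal constant in the Cwikel--Lieb--Rozenblum inequality for these fractional Laplacians, in particular for $\sqrt{-\Delta}$ in dimensions two and three. In every dimension, for $d-2\le\alpha<d$, we show that $k$ distant equal balls maximise the $k$-th eigenvalue among sets of given measure up to the factor $2^{(d-\alpha)/2}d/\alpha$. For fixed $d-\alpha>2$, no factor independent of $d$ and $k$ is possible.
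\end{abstract}
\maketitle

\section{Introduction}

\subsection{} Let $0<\alpha<d$, $\theta=\alpha/d$ and $\beta=(d-\alpha)/2$. The operator $(-\Delta)^{-\alpha/2}$ in $\R^d$ has the kernel $\varepsilon(|x-y|)$, where
\[
\varepsilon(r)=\frac{\Gamma(\beta)}{2^\alpha\pi^{d/2}\Gamma(\alpha/2)}\,r^{-2\beta}.
\]
For a weight $0\le V\in L^{d/\alpha}(\R^d)$ we consider the Riesz potential
\[
\mathcal R_{\alpha,V}=V^{1/2}(-\Delta)^{-\alpha/2}V^{1/2}
\]
and its eigenvalues $\lambda_1(V)\ge\lambda_2(V)\ge\dots\ge0$. If $V$ is the characteristic function of a set $\Omega$, we write $\lambda_k(\Omega)$. By the Birman--Schwinger principle, the number of $\lambda_k(V)$ exceeding $1$ equals the number $N((-\Delta)^{\alpha/2}-V)$ of negative eigenvalues of a Schr\"odinger operator. The case $\alpha=1$ describes a massless relativistic particle.

\subsection{} Rozenblum, Ruzhansky and Suragan \cite{RRS} proved that, among sets of given measure, the ball maximises $\lambda_1(\Omega)$ and the Schatten norms of integer order. They also showed that two distant equal balls approach the supremum of $\lambda_2(\Omega)$. For general $k$ they used Cwikel's estimate \cite{Cw},
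\begin{equation}\label{cw}
\lambda_k(V)\le Ck^{-\theta}\|V\|_{d/\alpha},
\end{equation}
with an unspecified constant. This estimate is equivalent to the Cwikel--Lieb--Rozenblum (CLR) inequality \cite{Cw,L76,Ro}.

We ask whether the pattern seen for $k=1,2$ continues: is the $k$-th eigenvalue maximised by $k$ distant copies of the maximiser of the first one? Our results are as follows.

\begin{itemize}
\item For weights the answer is yes, for all $k$, if $d\le3$ and $d/3\le\alpha\le d/2$. This determines the best constant in \eqref{cw}. In particular,
\begin{equation}\label{rel}
N(\sqrt{-\Delta}-V)\le\frac1\pi\int_{\R^2}V^2,
\qquad
N(\sqrt{-\Delta}-V)\le\frac1{2\pi^2}\int_{\R^3}V^3
\end{equation}
in dimensions two and three respectively, and both constants are optimal.

\item For sets the answer is yes up to the factor $2^\beta d/\alpha$, in every dimension, if $d-\alpha\le2$. This covers the polyharmonic Newton potentials of order $2m$ in dimensions $2m+1$ and $2m+2$. The threshold $2$ cannot be raised.
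\end{itemize}

We do not determine the best constant in \eqref{cw} for other orders, nor the exact supremum of $\lambda_k(\Omega)$ for $k\ge3$.

\subsection{} The problem of the best CLR constant goes back to Lieb and Thirring \cite{LT} and to Glaser, Grosse and Martin \cite{GGM}; see the survey \cite{Fr}. To our knowledge, its value has not been published for any pair $(d,\alpha)$. For $\sqrt{-\Delta}$ in $\R^3$, Daubechies \cite{Da} obtained about $6.08$ times the semiclassical constant $1/(6\pi^2)$. The improvements in \cite{HKRV,CR} leave this factor above $5$. By \eqref{rel}, the true factor is $3$.

The problem with fixed $k$ has been studied for $\alpha=2$ in \cite{AH,FGL}, for higher even orders in \cite{HPP}, and for fractional orders in \cite{LZ}. For $\alpha=2$ the answer to our question is known to be positive for $k=2$, and negative for $k=d+2$ when $d\ge7$ \cite{GGM,FGL}. The one-bound-state constant has recently been shown to be optimal in the one-dimensional Lieb--Thirring inequalities for $-d^2/dx^2-V$ with exponent between $1/2$ and $3/2$ \cite{RS,OAI}. We do not use those results.

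\subsection{} Both proofs rest on Schoenberg's observation \cite{Sch} that $|x-y|^{d-\alpha}$, the reciprocal of the kernel, is of negative type when $d-\alpha\le2$. For the first result we allow operator-valued weights, as in the work of Laptev and Weidl \cite{LW}. Such a weight can be rotated into new internal directions without changing its norm. This acts on the kernel by Schur multiplication, an operation used in a different way in \cite{HLT}. The main step shows that a rotation improves the weight unless its first $k$ eigenvalues coincide and it comes from a positive definite matrix solution of a Lane--Emden equation. We classify these solutions by a matrix version of the method of moving planes \cite{GNN,CLO}.

Section \ref{s:res} contains the preliminaries and the statements. Sections \ref{s:one} and \ref{s:two} contain the proofs and can be read independently.

\section{Main results}\label{s:res}

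\subsection{The operator $\mathcal R_{\alpha,V}$ and its properties} Put
\[
q_0=\frac d\alpha,\qquad \mu=\frac{\Gamma(d-\beta)}{\Gamma(\beta)},\qquad S_{\alpha,d}=\mu\,|\Sd|^{\theta}.
\]
Lieb's sharp Sobolev inequality \cite{L83} states that
\[
\ip u{(-\Delta)^{\alpha/2}u}\ge S_{\alpha,d}\|u\|_{d/\beta}^2 .
\]
Equivalently, $\lambda_1(V)\le S_{\alpha,d}^{-1}\|V\|_{q_0}$, with equality for $V_0(x)=(1+|x|^2)^{-\alpha}$.

We allow $V(x)$ to be a nonnegative operator in a separable Hilbert space, with $\int\Tr V^{q_0}<\infty$. By the Sobolev and H\"older inequalities, $(-\Delta)^{-\alpha/4}V(-\Delta)^{-\alpha/4}$ depends continuously on $V\in L^{q_0}(\R^d;\mathfrak S^{q_0})$. Approximating by simple weights of finite rank, we see that this operator is compact and that every $\lambda_k(V)$ is continuous in $V$.

It is convenient to pass to the sphere $\Sd$ with its normalised measure. Let $K$ be the operator with kernel $K(x,y)=c|x-y|^{-2\beta}$, where $c$ is chosen so that $K1=1$. Then $H=K^{-1}$ is a positive elliptic operator of order $\alpha$, with form domain $\mathcal H=H^{\alpha/2}(\Sd)$. Identify $z\in\R^d$ with its stereographic image, and put $j(z)=2/(1+|z|^2)$. The conformal covariance of the Riesz kernel \cite{L83} reads
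\begin{equation}\label{conf}
(-\Delta)^{\alpha/2}(j^\beta\varphi)=\mu\,j^{d-\beta}H\varphi .
\end{equation}
Since the surface element of the sphere is $j^d\,dz$, this gives the following.

\begin{prop}\label{p:sph}
If $V=\mu j^\alpha W$, then $\mathcal R_{\alpha,V}$ and $W^{1/2}KW^{1/2}$ have the same nonzero eigenvalues, and
\[
\int_{\R^d}\Tr V^{q_0}=S_{\alpha,d}^{q_0}\int_{\Sd}\Tr W^{q_0}.
\]
\end{prop}

\subsection{Formulation of main results}

\begin{thm}\label{t:one}
Let $d\in\{1,2,3\}$ and $d/3\le\alpha\le d/2$. For every scalar or operator-valued weight $V\ge0$ and every $k\ge1$,
\begin{equation}\label{main}
\lambda_k(V)\le S_{\alpha,d}^{-1}\Big(\frac1k\int_{\R^d}\Tr V^{d/\alpha}\Big)^{\alpha/d}.
\end{equation}
Consequently,
\[
N\big((-\Delta)^{\alpha/2}-V\big)\le S_{\alpha,d}^{-d/\alpha}\int_{\R^d}\Tr V^{d/\alpha},
\]
and this constant is optimal. For each $k$, equality in \eqref{main} is approached by sums of $k$ translates of $V_0$ whose mutual distances tend to infinity. If $k\ge2$ and $(d,\alpha)\ne(3,1)$, no nonzero scalar weight gives equality.
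\end{thm}

Since $S_{1,2}^2=\pi$ and $S_{1,3}^3=2\pi^2$, this contains \eqref{rel}.

\begin{thm}\label{t:two}
Let $B$ be a ball in $\R^d$, and let
\[
\Lambda_k=\sup\{\lambda_k(\Omega):\ |\Omega|=k|B|\}.
\]
If $d-\alpha\le2$, then for every $k\ge1$
\begin{equation}\label{sets}
\lambda_1(B)\le\Lambda_k\le\int_B\varepsilon(|y-y_B|)\,dy\le2^\beta\,\frac d\alpha\,\lambda_1(B),
\end{equation}
where $y_B$ is the centre of $B$. If $d-\alpha>2$ is fixed and $d\to\infty$, then $\sup_k\Lambda_k/\lambda_1(B)\to\infty$.
\end{thm}

\begin{rem}
For $k=1$ the middle inequality in \eqref{sets} is the Schur test. The theorem says that the same bound holds for every eigenvalue, with $|\Omega|$ replaced by $|\Omega|/k$. For $\alpha=2m$ and $d\in\{2m+1,2m+2\}$, it bounds from below all eigenvalues of the nonlocal boundary value problem for $(-\Delta)^m$ considered in \cite{RRS}.
\end{rem}

\section{Proof of Theorem \ref{t:one}}\label{s:one}

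We work on $\Sd$, with weights acting in the real space $\ell^2$. This loses nothing, because regarding a complex space as a real one doubles both multiplicities and traces. For matrix-valued functions we write $\ip X{X'}=\int\Tr X^*X'$, and operators act on them column by column. The Hilbert--Schmidt norm of a matrix is denoted by $|\cdot|$. The positive and negative parts of a self-adjoint $T$ are $T_\pm\ge0$.

\subsection{A minimisation problem} Let $\nu(V)$ be the number of eigenvalues $\ge1$ of $V^{1/2}KV^{1/2}$. It is the largest dimension of a space of $\ell^2$-valued functions in $\mathcal H$ on which the form
\[
Q_V(u)=\ip u{Vu}-\ip u{Hu}
\]
is nonnegative. For $q\ge q_0$ put
\[
m_k=\inf\Big\{\int_{\Sd}\Tr V^q:\ V\ge0,\ \nu(V)\ge k\Big\},
\qquad p=\frac{q+1}{q-1}.
\]
Our aim is to prove that $m_k\ge k$.

\begin{lem}\label{l:ex}
If $q>q_0$, the infimum $m_k$ is attained.
\end{lem}

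\begin{proof}
Take a minimising sequence $V_i$, and functions $U_i(x):\R^k\to\ell^2$ such that
\[
\ip{U_i\xi}{HU_i\xi}=|\xi|^2\le\ip{U_i\xi}{V_iU_i\xi},\qquad \xi\in\R^k.
\]
Expand $U_i=\sum_{l\ge1}e_l(x)C_{i,l}$ in scalar eigenfunctions $e_l$ of $H$. Each $C_{i,l}$ has rank at most $k$. Applying a constant isometry of $\ell^2$ to $U_i$ and conjugating $V_i$ by it, we may assume that the range of $C_{i,l}$ lies in the first $2kl$ coordinates, for all $l$. (Send a Gram--Schmidt basis of the successive ranges to the even coordinate vectors, and its orthogonal complement into the span of the odd ones.)

The eigenvalues of $H$ tend to infinity, so $(U_i)$ is now precompact in $L^2$. By the Sobolev inequality it is also precompact in $L^{2q/(q-1)}$, as $2q/(q-1)<d/\beta$. Along a subsequence, $U_i\to U$ in this space and weakly in $\mathcal H$, and $V_i\to V$ weakly in $L^q(\Sd;\mathfrak S^q)$. Hence
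\[
\ip{U\xi}{HU\xi}\le|\xi|^2\le\ip{U\xi}{VU\xi}.
\]
Thus $\nu(V)\ge k$, and $\int\Tr V^q\le m_k$ by weak lower semicontinuity.
\end{proof}

The next lemma contains the usual Euler--Lagrange equation (compare \cite{AH,FGL}), together with an additional inequality coming from rotations.

\begin{lem}\label{l:el}
Let $q\ge q_0$ and let $V$ attain $m_k$. Then all $V(x)$ are supported on one finite-dimensional subspace, which we take minimal and identify with $\R^n$. There is a continuous function $U$ with values in the $n\times m$ matrices, for some $m$, such that
\begin{equation}\label{el}
UU^*=V^{q-1},\qquad U=KF,\quad\text{where } F=VU.
\end{equation}
Moreover, every bounded measurable matrix function $\Psi$ with $n$ columns satisfies
\begin{equation}\label{stab}
\ip{\Psi F}{K\Psi F}\le\ip{\Psi F}{\Psi U}.
\end{equation}
\end{lem}

\begin{proof}
Let $\mathcal W$ be the span of the solutions of $KVu=\lambda u$ with $\lambda\ge1$, and let $\mathcal N$ be the space of those with $\lambda=1$. The form $Q_V$ is nonnegative on $\mathcal W$, with null space $\mathcal N$. We have $\mathcal N\ne0$, since otherwise $V$ could be scaled down.

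Take $0\le W\in L^q(\Sd;\mathfrak S^q)$ and a bounded measurable function $\Psi(x):\ell^2\to\R^s$, with $s$ arbitrary. For small $t>0$ define isometries $E_t(x):\ell^2\to\ell^2\oplus\R^s$ by
\[
E_t\xi=\big((1-t\Psi^*\Psi)^{1/2}\xi,\ \sqrt t\,\Psi\xi\big),
\]
and put
\[
V_t=E_t\big(V+t(W-V)\big)E_t^*,\qquad u_t=\big(u,\ \sqrt t\,K\Psi Vu\big),\quad u\in\mathcal W.
\]
Here $u_t\in\mathcal H$, because $Vu\in L^{2d/(d+\alpha)}$. In $L^{d/\beta}$ we have
\[
E_t^*u_t=u+t\big(\Psi^*K\Psi Vu-\tfrac12\Psi^*\Psi u\big)+O(t^2).
\]
Therefore
\[
Q_{V_t}(u_t)=Q_V(u)+tB(u)+O(t^2),\qquad \int\Tr V_t^q=m_k+tqb+o(t),
\]
where
\begin{gather*}
B(u)=\ip u{(W-V)u}+\ip{\Psi Vu}{K\Psi Vu}-\ip{\Psi Vu}{\Psi u},\\
b=\int\Tr V^{q-1}(W-V).
\end{gather*}
If $B$ is positive definite on $\mathcal N$, then $Q_{V_t}(u_t)$ is positive definite on $\mathcal W$ for small $t$. In that case $\nu(V_t)\ge k$, and so $b\ge0$.

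The pairs $(B|_{\mathcal N},b)$ form a convex set. Indeed, they depend affinely on $W$ and on the kernel $\Psi(x)^*\Psi(y)$, and convex combinations of such kernels are obtained by stacking multiples of the $\Psi$'s. This set does not meet the open cone $\{B>0,\ b<0\}$. By separation, there are $u_1,\dots,u_m\in\mathcal N$ and $c\ge0$, not all zero, such that
\[
\sum_iB(u_i)\le cb\quad\text{for all } W,\Psi.
\]
The choices $\Psi=0$ and $W=0,2V$ give $\sum_i\ip{u_i}{Hu_i}=cm_k$. Hence $c>0$, and we normalise $c=1$.

Put $U=(u_1,\dots,u_m)$, so that $U=KVU$. Taking $W=V$ gives \eqref{stab}. Taking $\Psi=0$ with all $W\ge V$, and then with $W=0$, shows that $X=V^{q-1}-UU^*$ satisfies $X\ge0$ and $\Tr VX=0$ almost everywhere. So the range of $X$ lies in $\ker V$. As $0\le X\le V^{q-1}$, it follows that $X=0$.

Regularity follows by the standard argument. Write $\|V(x)\|=v_1+v_2$, with $v_1\ge0$ small in $L^{q_0}$ and $v_2\ge0$ bounded. Given $r_1<\infty$, we can arrange that $f\mapsto K(v_1f)$ is a contraction in $L^r$ for all $r\in[d/\beta,r_1]$. The inequality $|U|\le(1-Kv_1)^{-1}K(v_2|U|)$ then gives $U\in L^{r_1}$ in finitely many steps. Since $|F|\le|U|^p$, the function $U=KF$ is continuous.

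Finally, $F=U(U^*U)^{1/(q-1)}$. Thus all rows $g=\xi^*U$, $\xi\in\ell^2$, solve the same Fredholm equation $g=K\big(g(U^*U)^{1/(q-1)}\big)$. Its solution space is finite-dimensional, so $\{\xi:\xi^*U\equiv0\}$ has finite codimension. Its orthogonal complement is the required subspace.
\end{proof}

\subsection{Positivity of minimisers} This is the main step. It is valid in every dimension.

\begin{prop}\label{p:pos}
Let $0<\beta<1$ and $q\ge q_0$, and let $V$ and $n$ be as in Lemma \ref{l:el}. Then $n\ge k$, and $V=G^{p-1}$ for a continuous positive definite $n\times n$ matrix function $G$ satisfying
\begin{equation}\label{le}
G=K(G^p).
\end{equation}
\end{prop}

\begin{proof}
Write the polar decomposition $U=GJ$, where $G=(UU^*)^{1/2}$ and $JJ^*$ is the projection onto the range of $G$. Then $V=G^{p-1}$ and $F=G^pJ$. Put
\[
Y=G^{p/2},\qquad Z=YJ,\qquad A=V^{1/2}KV^{1/2},
\]
and consider the bounded self-adjoint operator
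\[
M=YKY-G=G^{1/2}(A-1)G^{1/2}
\]
in $L^2(\Sd;\R^n)$. Since $A$ is compact, $M_+$ has finite rank. By \eqref{el}, $MZ=0$.

We shall twice use the following fact:
\begin{equation}\label{fact}
\text{if } \ip{h\varphi}{Mh\varphi}\ge0 \text{ for all polynomials } h, \text{ then } G^{1/2}\varphi=0.
\end{equation}
Indeed, the compact operator $A$ is then $\ge1$ on the space of functions $hG^{1/2}\varphi$. This space must be finite-dimensional, which forces $G^{1/2}\varphi=0$.

\smallskip
\emph{Step 1: the reciprocal kernel.} Since $0<\beta<1$, we have $(1-t)^\beta=1-\sum_{l\ge1}b_lt^l$ with all $b_l>0$ and $\sum b_l=1$. Expanding the powers of $t=x\cdot y$ gives
\[
\frac1{K(x,y)}=\kappa\Big(1-\sum_ih_i(x)h_i(y)\Big),\qquad\sum_ih_i^2=1,\qquad\kappa>0,
\]
where the $h_i$ are positive multiples of all the nonconstant monomials. The map
\[
\mathcal D(T)=\kappa\Big(T-\sum_ih_iTh_i\Big)
\]
divides integral kernels by $K(x,y)$ and annihilates multiplication operators. Hence $\mathcal D(M)$ has the kernel $Y(x)Y(y)$. Using $M_+=M+M_-$ and $M_+M_-=0$, we obtain
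\begin{equation}\label{dir}
\iint\frac{|M_+(x,y)|^2}{K(x,y)}=\Tr\big(M_+\mathcal D(M_+)\big)=\ip Y{M_+Y}-\eta,
\end{equation}
where
\[
\eta=\kappa\sum_i\Tr(M_+h_iM_-h_i)\ge0.
\]
This sign is the Markov property of noncommutative Dirichlet forms \cite{AHK}.

\smallskip
\emph{Step 2: the rotation.} Note that $\ip F{KF}=\int\Tr G^{p+1}=\ip Y{GY}$. We apply \eqref{stab} with $\Psi=J^*$. Since $J^*F=Z^*Z$, this gives
\[
\ip{Z^*Z}{K(Z^*Z)}\le\ip Y{GY}.
\]
Put $R(x,y)=Y(x)Y(y)-Z(x)Z(y)^*$. Expanding the square, which is the defect in the Araki--Yamagami inequality \cite{AY}, we get
\begin{equation}\label{ay}
\begin{split}
\iint K|R|^2&=\ip{Y^2}{K(Y^2)}-2\ip F{KF}+\ip{Z^*Z}{K(Z^*Z)}\\
&\le\ip Y{MY}.
\end{split}
\end{equation}
As $M_+Z=0$, we also have $\iint\Tr M_+(x,y)^*R(x,y)=\ip Y{M_+Y}$. Together with \eqref{dir} and \eqref{ay}, this yields
\[
0\le\iint K\Big|R-\frac{M_+(x,y)}{K}\Big|^2\le\ip Y{MY}-\ip Y{M_+Y}-\eta\le-\eta .
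\]
Thus $\eta=0$. If $\varphi$ is in the range of $M_+$, it follows that $M_-h\varphi=0$ for every polynomial $h$. By \eqref{fact}, $G^{1/2}\varphi=0$. Then $M\varphi=0$, and so $\varphi=0$. We have proved that $M\le0$.

\smallskip
\emph{Step 3: the equation.} Now \eqref{ay} gives $R=0$, and hence
\[
G(x)^pG(y)^p=F(x)F(y)^*.
\]
Applying $K$ in both variables and putting $x=y$, we get $(K(G^p))^2=UU^*=G^2$. Both $K(G^p)$ and $G$ are nonnegative matrices, so \eqref{le} holds. In particular $G\ge(\min K)\int G^p$, and the last matrix is positive definite by the minimality of $n$.

\smallskip
\emph{Step 4: the multiplicity.} Since $G$ is invertible and $M\le0$, we have $A\le1$. Therefore $k\le\nu(V)=\dim\ker M$. Let $\varphi\in\ker M$ satisfy the $n$ linear conditions $\int Y\varphi=0$. Then
\[
0=\ip\varphi{\mathcal D(M)\varphi}=-\kappa\sum_i\ip{h_i\varphi}{Mh_i\varphi}.
\]
Hence $Mh_i\varphi=0$ for all $i$, and $\varphi=0$ by \eqref{fact}. Thus $\dim\ker M\le n$.
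\end{proof}

\subsection{Moving planes for matrices} The function $A\mapsto A^p$ does not preserve the order of matrices when $p>1$. For $2\le p\le3$ it has a weaker property, which is enough for a maximum principle. The same range appears in the work of Bhatia and Sano on Loewner matrices \cite{BhS}.

\begin{lem}\label{l:mat}
Let $2\le p\le3$, let $A,B$ be positive definite matrices, and let $D=B-A$.
\begin{enumerate}
\item If $D\ge0$ and $D\xi=0$, then $\xi^*B^p\xi\ge\xi^*A^p\xi$.
\item In general, $\Tr D_-(A^p-B^p)\le p(\|A\|+\|B\|)^{p-1}|D_-|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), put $\zeta=A\xi=B\xi$. The claim becomes $\zeta^*B^{p-2}\zeta\ge\zeta^*A^{p-2}\zeta$, which is the L\"owner--Heinz inequality.

For (2), put $C=A+D_+=B+D_-$. Applying (1) to $A$, $C$ and vectors in the range of $D_-$ gives $\Tr D_-A^p\le\Tr D_-C^p$. A Lipschitz function of symmetric matrices is Lipschitz in the Hilbert--Schmidt norm with the same constant, so $|C^p-B^p|\le p\|C\|^{p-1}|D_-|$. Finally, $\|C\|\le\|A\|+\|B\|$.
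\end{proof}

\begin{prop}\label{p:liou}
Let $\alpha<2$, $2\le p\le3$ and $p<(d+\alpha)/(d-\alpha)$. Then $G\equiv I$ is the only continuous positive definite solution of \eqref{le}.
\end{prop}

\begin{proof}
By elliptic regularity $G$ is smooth. By \eqref{conf}, the function $u=j^\beta G$ on $\R^d$ satisfies
\[
(-\Delta)^{\alpha/2}u=\mu j^\tau u^p,\qquad\tau=d-\beta-p\beta>0,
\]
and
\begin{equation}\label{two}
cj^\beta I\le u\le Cj^\beta I.
\end{equation}
For $t>0$ let $\Sigma_t=\{z_1>t\}$, and let $z^t$ be the reflection of $z$ in $\partial\Sigma_t$. Put $u_t(z)=u(z^t)$ and $D=u_t-u$. Since $j(z^t)>j(z)$ in $\Sigma_t$, we have the strict matrix inequality
\begin{equation}\label{diff}
(-\Delta)^{\alpha/2}D>\mu j^\tau(u_t^p-u^p)\quad\text{in }\Sigma_t.
\end{equation}
Let $\Gamma_t=\{z\in\Sigma_t:D_-(z)\ne0\}$. We make two claims.

\smallskip
(a) \emph{Either $\Gamma_t$ is empty or $\int_{\Gamma_t}j^d\ge c_0$, where $c_0>0$ does not depend on $t$.}

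On symmetric matrix functions that are odd under the reflection, the form of $(-\Delta)^{\alpha/2}$ can be written as
\[
\mathcal E(f,g)=\iint_{\Sigma_t\times\Sigma_t}k_t(z,z')\Tr\big(f(z)-f(z')\big)\big(g(z)-g(z')\big)+\int_{\Sigma_t}\kappa_t\Tr fg .
\]
Here $\kappa_t\ge0$, and $k_t$ is a positive multiple of $|z-z'|^{-d-\alpha}-|z^t-z'|^{-d-\alpha}\ge0$. For symmetric matrices $X,X'$ we have
\[
|X_--X'_-|^2\le-\Tr(X_--X'_-)(X-X'),
\]
because $\Tr X_-X'_+$ and $\Tr X'_-X_+$ are nonnegative. Hence the odd extension $w$ of $D_-|_{\Sigma_t}$ has finite energy, and $\mathcal E(w,w)\le-\mathcal E(w,D)$.

On $\Gamma_t$, the bounds \eqref{two} imply $j(z^t)\le Cj(z)$, and so $\|u_t\|\le Cj^\beta$. Note also that $\tau+(p-1)\beta=\alpha$. By \eqref{diff}, Lemma \ref{l:mat}(2), and the H\"older and Sobolev inequalities,
\begin{align*}
\mathcal E(w,w)&\le2\mu\int_{\Gamma_t}j^\tau\Tr D_-(u^p-u_t^p)\\
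&\le C\int_{\Gamma_t}j^\alpha|w|^2\le C\Big(\int_{\Gamma_t}j^d\Big)^{\theta}\mathcal E(w,w).
\end{align*}
This proves (a).

\smallskip
(b) \emph{If $\Gamma_t$ is empty, then $D$ is positive definite throughout $\Sigma_t$.}

Otherwise $D(z_0)\xi=0$ for some $z_0\in\Sigma_t$ and $\xi\ne0$. The scalar function $g=\xi^*D\xi$ is odd, is nonnegative in $\Sigma_t$, and vanishes at $z_0$. Thus $(-\Delta)^{\alpha/2}g(z_0)$ is a negative multiple of $\int_{\Sigma_t}k_t(z_0,z)g(z)\,dz\ge0$. But \eqref{diff} and Lemma \ref{l:mat}(1) show that it is strictly positive. This contradiction proves (b).

\smallskip
By (a), the set of $t>0$ with $\Gamma_t=\emptyset$ contains all large $t$. It is closed in $(0,\infty)$ by continuity. It is also open: if it contains $t_0$, then (b) and dominated convergence give $\int_{\Gamma_t}j^d\to0$ as $t\to t_0$, and (a) applies. So it is all of $(0,\infty)$.

Letting $t\to0$, and repeating the argument in the opposite direction, we find that $u$ is even in $z_1$. The stereographic coordinates were arbitrary, so $G$ is invariant under all reflections of $\Sd$. Hence $G$ is constant, and $G=G^p$ gives $G=I$.
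\end{proof}

\subsection{End of the proof} Let $d\le3$, and suppose first that $d/3<\alpha\le d/2$. Then $\alpha<2$, $\beta<1$ and $2\le q_0<3$. For $q_0<q\le3$ the exponent $p$ satisfies the assumptions of Proposition \ref{p:liou}. By Lemma \ref{l:ex} and Propositions \ref{p:pos} and \ref{p:liou}, the infimum $m_k$ is attained by a constant projection of rank $n\ge k$. Thus $m_k\ge k$ for all $k$, that is,
\begin{equation}\label{sub}
\nu(W)\le\int_{\Sd}\Tr W^q,\qquad q_0<q\le3 .
\end{equation}
For simple weights of finite rank we let $q\downarrow q_0$. By Proposition \ref{p:sph}, applied to $V/\lambda_k(V)$, this is \eqref{main} for a dense class of weights. The general case follows by continuity.

If $\alpha=d/3$, then $q_0=3$. As the order decreases to $d/3$, the kernels $K(x,\cdot)$ converge in $L^1(\Sd)$, so the operators $K$ converge in norm. We apply \eqref{sub} with $q=3$ to $(1+\delta)W$, for bounded $W$, pass to this limit, and then let $\delta\to0$. This proves \eqref{main} at the endpoint too.

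To see that the bound is sharp, let $V$ be a sum of $k$ translates of $V_0$, and use the corresponding translates of $(1+|x|^2)^{-\beta}$ as trial functions. As the distances tend to infinity, the mixed terms vanish. Hence $\liminf\lambda_k(V)\ge\lambda_1(V_0)$, while $\int V^{q_0}\to k\int V_0^{q_0}$. Multiplying $V$ by a constant slightly larger than $1/\lambda_k(V)$ shows that the CLR constant is optimal as well.

Finally, suppose that a nonzero scalar weight gives equality in \eqref{main}. After scaling and transfer to the sphere, it attains $m_k$ for $q=q_0$. If $(d,\alpha)\ne(3,1)$, then $\beta<1$, and Proposition \ref{p:pos} gives $k\le n=1$. \qed

\section{Proof of Theorem \ref{t:two}}\label{s:two}

We use a finite-dimensional version of the argument of Proposition \ref{p:pos}, in which a fixed point takes the place of the minimiser.

\begin{lem}\label{l:disc}
Let $0<\beta\le1$, and let $x_1,\dots,x_N\in\R^d$ be distinct. Put $T_{ij}=|x_i-x_j|^{-2\beta}$ for $i\ne j$, and $T_{ii}=0$. If $T$ has at least $k$ eigenvalues greater than $t>0$, then there is an orthogonal projection $P$ in $\R^N$, of rank at least $k$, such that
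\[
t\sum_iP_{ii}^2\le\sum_{i,j}T_{ij}P_{ij}^2 .
\]
\end{lem}

\begin{proof}
Increasing $t$ slightly, we may assume that it is not an eigenvalue. For a positive diagonal matrix $a$, let $M=a^{1/2}(T-t)a^{1/2}$, and let $P$ be the positive spectral projection of $M$. Since $M$ is invertible, $P$ depends continuously on $a$, and its rank is a constant $l\ge k$. Given $\delta\in(0,1)$, Brouwer's theorem provides $a\in[\delta,1+\delta]^N$ with $a_i=P_{ii}+\delta$ for all $i$.

By Schoenberg's theorem \cite{Sch}, there are vectors $\xi_i$ in a Hilbert space such that
\[
D_{ij}:=|x_i-x_j|^{2\beta}=|\xi_i-\xi_j|^2.
\]
Write $L=M_-$. From $M_+L=0$ and the Schur product theorem,
\[
\sum_{i,j}D_{ij}(M_+)_{ij}L_{ij}=-2\sum_{i,j}(\xi_i\cdot\xi_j)(M_+)_{ij}L_{ij}\le0 .
\]
Since $L=M_+-M$ and $L\ge0$, it follows that
\[
\sum_{i,j}D_{ij}L_{ij}^2\le-\sum_{i\ne j}\sqrt{a_ia_j}\,L_{ij}\le\sum_ia_iL_{ii}.
\]
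Also, $\Tr PL=0$ gives $\sum_{i\ne j}P_{ij}L_{ij}=-\sum_iP_{ii}L_{ii}$. Expanding the inequality $\sum_{i\ne j}T_{ij}(P_{ij}+D_{ij}L_{ij})^2\ge0$, we obtain
\[
\sum_{i,j}T_{ij}P_{ij}^2\ge\sum_i(2P_{ii}-a_i)L_{ii}\ge t\sum_iP_{ii}^2-\delta\Tr L .
\]
In the last step we used $L_{ii}\ge-M_{ii}=ta_i\ge tP_{ii}$. As $\Tr L$ stays bounded, it remains to let $\delta\to0$ along a sequence for which $P$ converges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:two}]
Let $B$ have centre $0$ and radius $r$. The first inequality in \eqref{sets} follows by taking $k$ distant copies of $B$.

For the second we show that, if $\beta\le1$, every set $\Omega$ of finite measure satisfies
\begin{equation}\label{split}
\lambda_k(\Omega)\le\varepsilon(r)\frac{|\Omega|}k+\int_B\big(\varepsilon(|y|)-\varepsilon(r)\big)\,dy .
\end{equation}
For $|\Omega|=k|B|$ this is the required bound. By continuity we may assume that $\Omega$ is a finite union of dyadic cubes. Divide it into $N$ cubes of side $h$, with centres $x_i$.

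Consider the matrix with entries $h^d\varepsilon(|x_i-x_j|)$ and zero diagonal. It represents an integral operator with a piecewise constant kernel. By the Schur test, this operator converges in norm to the Riesz potential on $\Omega$ as $h\to0$. So for $0<t<\lambda_k(\Omega)$ and small $h$, Lemma \ref{l:disc} gives a projection $P$ of rank $l\ge k$ with
\[
t\sum_iP_{ii}^2\le h^d\sum_{i\ne j}\varepsilon(|x_i-x_j|)P_{ij}^2 .
\]

We use $\varepsilon\le\varepsilon(r)+(\varepsilon-\varepsilon(r))_+$. Since $\sum_{i,j}P_{ij}^2=l$ and $\sum_iP_{ii}^2\ge l^2/N$, the first term contributes at most
\[
\varepsilon(r)h^dl\le\varepsilon(r)\frac{|\Omega|}k\sum_iP_{ii}^2 .
\]
Since $P_{ij}^2\le P_{ii}P_{jj}\le(P_{ii}^2+P_{jj}^2)/2$, the second term contributes at most
\[
\Big(h^d\sum_{0\ne y\in h\mathbb Z^d}\big(\varepsilon(|y|)-\varepsilon(r)\big)_+\Big)\sum_iP_{ii}^2 .
\]
Dividing by $\sum_iP_{ii}^2$, and letting $h\to0$ and then $t\uparrow\lambda_k(\Omega)$, we obtain \eqref{split}.

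For the third inequality, note that $\int_B\varepsilon(|y|)\,dy=(d/\alpha)|B|\varepsilon(r)$. The mean of $|x-y|^2$ over $B\times B$ is less than $2r^2$. The constant trial function and Jensen's inequality therefore give $\lambda_1(B)\ge2^{-\beta}|B|\varepsilon(r)$. This proves \eqref{sets}.

Finally, fix $\beta>1$ and take $r=1$. By scaling, $\Lambda_k\ge k^\theta\lambda_k(B)$. The Weyl asymptotics of Birman and Solomyak \cite{BS} give
\[
\lim_{k\to\infty}k^\theta\lambda_k(B)=\big((2\pi)^{-d}|B|^2\big)^\theta .
\]
By the Schur test, $\lambda_1(B)\le\int_B\varepsilon(|y|)\,dy$. Hence, by Stirling's formula,
\[
\sup_k\frac{\Lambda_k}{\lambda_1(B)}\ge
\frac{\theta\,\Gamma(\alpha/2)\,\Gamma(d/2+1)^{1-2\theta}}{\Gamma(\beta)}
\sim\frac{e^{-2\beta}}{\Gamma(\beta)}\Big(\frac d2\Big)^{\beta-1}
\qquad(d\to\infty),
\]
which tends to infinity.
\end{proof}

\end{document}
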